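\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Se}{\mathbb{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ms}{\mathsf{m}}
\newcommand{\sq}{\square}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}

\title{The Optimal Exponent for Positivity of Riesz Kernels}
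\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Negative powers of a hyperbolic polynomial $p$ are Laplace transforms of distributions on the dual cone. We prove that these Riesz distributions are positive for all exponents $\alpha\geq (n-2)/2$, where $n$ is the number of variables. Equivalently, $p^{-\alpha}$ is completely monotone. The bound holds in every degree, and the Lorentz form shows that it is optimal for every $n$. It replaces the bound $4096\,n^2$ due to Wei. The proof realizes an oscillatory integral as the central charge of a stability condition, and it confines the Harder--Narasimhan phases by a barrier.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

A smooth function $f$ on an open convex cone $\cC\subset\R^n$ is called \emph{completely monotone} when
\[
(-1)^kD_{v_1}\cdots D_{v_k}f(x)\,\geq\,0\qquad\text{for all $k\geq0$ and } x,v_1,\dots,v_k\in\cC .
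\]
These infinitely many inequalities hold exactly when $f$ is the Laplace transform of a positive measure on the dual cone $\cC^*$; see \cite[Theorem 2.2]{SS}.

Let $f=p^{-\alpha}$, where $p$ is a homogeneous polynomial and $\alpha>0$. Complete monotonicity forces $p$ to be \emph{hyperbolic} \cite[Corollary 2.3]{SS}: for $e\in\cC$ and $x\in\R^n$, all zeros of $t\mapsto p(te-x)$ are real. From now on, $\cC$ is the hyperbolicity cone, i.e.\ the component of $\{p>0\}$ that contains $e$. For every hyperbolic $p$ there is a unique distribution $q_\alpha$, supported on $\cC^*$, with
\begin{equation}\label{eq:riesz}
p(x)^{-\alpha}\,=\,\int_{\cC^*}e^{-\langle y,x\rangle}q_\alpha(y)\,dy\qquad\text{for }x\in\cC .
\end{equation}
This is the \emph{Riesz kernel} \cite{ABG,Gar}. For which $\alpha$ is it nonnegative?

For the Lorentz form $x_1^2-x_2^2-\cdots-x_n^2$ and $\alpha>0$, the answer is $\alpha\geq(n-2)/2$. This is part of Gindikin's theorem on symmetric cones; see \cite{Gin} and \cite[Theorem 1.9]{SS}. Scott and Sokal \cite{SS} asked whether every hyperbolic polynomial admits some exponent. Micha\l ek, Sturmfels, Uhler and Zwiernik \cite[Conjecture 3.5]{MSUZ} conjectured that it does. Kozhasov, Micha\l ek and Sturmfels \cite{KMS} confirmed this for the elementary symmetric polynomials. Wei \cite{Wei} recently proved the conjecture in general, by showing that $q_\alpha$ is close to its Gaussian approximation when $\alpha\geq4096\,n^2$. He also showed that this approximation needs $\alpha$ of order $n^2$.

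We determine the exact universal threshold. The Lorentz form is the worst case.

\begin{thm}\label{thm:main}
Let $p$ be a hyperbolic polynomial of any degree in $n\geq2$ variables. Then $p^{-\alpha}$ is completely monotone on its hyperbolicity cone for all real $\alpha\geq(n-2)/2$. For each $n$, this bound is best possible.
\end{thm}

Here is the idea. The value $q_\alpha(y)$ is essentially the integral of a holomorphic form $e^{\Phi}dz$ over $i\R^d$, where $d=n-1$. We would like to move this cycle until the phase of the form on it stays within $\pm\pi/2$. A cycle that is a gradient graph over $i\R^d$ loses at most $\pi/2$ of phase per variable. Passing around the hypersurface $p=0$ gains $\pi\alpha$. The condition $\pi\alpha-d\pi/2\geq-\pi/2$ is our threshold. To make this count rigorous, we replace cycles by complexes of modules, and we replace moving them by taking Harder--Narasimhan filtrations.

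The principle that a holomorphic volume form should define a stability condition goes back to Thomas and Yau \cite{TY}, Bridgeland \cite{Bri} and Joyce \cite{Joy}; see also \cite{HKKP}. For $d=1$ it is a theorem of Haiden, Katzarkov and Kontsevich \cite{HKK}, whose dictionary between arcs and modules guides our construction. Adding one variable at a time is modeled on Liu's work \cite{Liu} on products with curves and on the proposal in \cite{HKS}. Section~\ref{sec6} adapts Langton's algorithm \cite{Lan}, in the spirit of \cite{AP}. No symplectic geometry is used in the proofs.

This paper is organized as follows. Section~\ref{sec2} reduces Theorem~\ref{thm:main} to an inequality for Gaussian integrals. Section~\ref{sec3} uses hyperbolicity to construct a barrier. Sections~\ref{sec4} and~\ref{sec5} build stability conditions whose central charges are integrals over chains in a fine grid. In Section~\ref{sec6} we allow these chains to move across the grid points. Section~\ref{sec7} completes the proof and gives applications. One of them concerns the conjecture of Scott and Sokal on elementary symmetric polynomials, which we approach but do not settle.

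\section{Gaussian Integrals}\label{sec2}

Put $d=n-1$ and $m=\deg p$. We choose coordinates so that $e=(1,0)\in\R\times\R^d$ lies in $\cC$ and $p(e)=1$. Recall that $|p(x+i\xi)|\geq p(x)$ for $x\in\cC$ and real $\xi$. Hence $\log p$ is defined on the tube over $\cC$.

\begin{thm}\label{thm:gauss}
If $d\geq2$, $\alpha>(d-1)/2$ and $\kappa>0$, then
\begin{equation}\label{eq:gauss}
\int_{\R^d}p(1,i\xi)^{-\alpha}\,e^{-\kappa|\xi|^2}\,d\xi\,\geq\,0 .
\end{equation}
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main} from Theorem~\ref{thm:gauss}]
Sharpness comes from the Lorentz form. By continuity we may assume $\alpha>(n-2)/2$. If $n=2$ or $m\leq2$, then $p$ is a product of linear forms or a Lorentz form in at most $n$ variables, and the result is known. In all other cases we have $m\alpha>d$, unless $n=m=3$.

Suppose $m\alpha>d$. By homogeneity, $q_\alpha(t,ty)=t^{m\alpha-n}\mu(y)$ for a compactly supported distribution $\mu$ on $\R^d$. For $y\in\R^d$, apply \eqref{eq:gauss} to the polynomial $p(x_0-y\cdot z,z)$. By \eqref{eq:riesz}, the result is
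\[
\int_0^\infty t^{m\alpha-d-1}e^{-t}\,(\mu*G_{2\kappa/t^2})(y)\,dt\,\geq\,0,
\]
where $G_v$ is the centered Gaussian density of variance $v$. Pair this with a test function $\chi\geq0$. The numbers $\langle\mu*G_v,\chi\rangle$ are bounded uniformly in $v$. Letting $\kappa\to0$ gives $\Gamma(m\alpha-d)\langle\mu,\chi\rangle\geq0$. Hence $q_\alpha\geq0$.

Finally, let $n=m=3$. By \cite{HV}, $p$ is the determinant of a symmetric $3\times3$ matrix of linear forms that is positive definite on $\cC$. After a congruence, its last row $(b^T,\ell)$ vanishes at some real zero $x\ne0$ of $p$. So the entries of $b$ are combinations of $\ell$ and one more linear form $\ell'$. Write $p=\ell\det(M-bb^T/\ell)$. For $\alpha\geq1/2$, Gindikin's theorem gives a positive measure $\nu$ on the positive semidefinite $2\times2$ matrices with
\[
p^{-\alpha}=\int\ell^{-\alpha}\exp\bigl(-\tr(TM)+b^TTb/\ell\bigr)\,d\nu(T).
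\]
Up to the exponential of a linear form, the integrand equals
\[
\ell^{-\alpha}e^{\gamma^2\ell'^2/\ell}=\pi^{-1/2}\,\ell^{1/2-\alpha}\int_\R e^{-w^2\ell+2\gamma w\ell'}\,dw
\]
for some real $\gamma$. This is the Laplace transform of a positive measure. Therefore so is $p^{-\alpha}$, and $q_\alpha\geq0$ by uniqueness.
\end{proof}

The rest of the paper proves Theorem~\ref{thm:gauss}. The integral \eqref{eq:gauss} is real, and it is continuous in $p$. Multiplying $p$ by $x_0^2-\varepsilon\,z\cdot z$, we may assume that
\[
K=\{x\in\R^d:(1,x)\in\cC\}
\]
is bounded. By Nuij's density theorem \cite{Nui}, we may also assume that $p$ is \emph{strictly} hyperbolic. Then its real hypersurface is smooth, its restriction to any projective line that meets $\cC$ has simple zeros, and $K$ is strictly convex.

\section{Barriers}\label{sec3}

Fix $\alpha'$ with $(d-1)/2<\alpha'<\alpha$. We write $z=x+i\xi$, and we set
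\[
\Phi(z)=\kappa\,z\cdot z-\alpha\log p(1,z)\qquad\text{on }K+i\R^d .
\]
In this section we approximate $\Phi$ by a function that is holomorphic on a product of rectangles, while keeping a record of the phase $\pi\alpha$ gained at $\partial K$. The letters $c$ and $C$ denote positive constants.

A \emph{potential} is a function $g=g_0+g_1|\xi|_1$ on $\R^d$, where $g_0$ and $g_1$ have H\"older continuous gradients. Its \emph{graph} is the set of points $\nabla g(\xi)+i\xi$. Here the derivative of $|\xi_j|$ at $0$ takes all values in $[-1,1]$.

\begin{prop}\label{prop:barrier}
There is $s>0$, with $[-s,s]^d\subset K$, such that the following holds for all large $b$ and all $\varepsilon>0$. There exist a rectangle $\Pi=[-a,a]+i[-b,b]$, a potential $g$, a constant $C$ and, for each small $\eta>0$, a holomorphic function $\Psi$ near $\Pi^d$ with $\Psi(\bar z)=\overline{\Psi(z)}$, such that:
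\begin{enumerate}
\item[(i)] $|\partial_jg|\leq a$, and $g=a|\xi|_1$ near $0$, and $g-s|\xi|_1$ is constant for $|\xi|\geq b/2$;
\item[(ii)] $|\Psi-\Phi|\leq\varepsilon$ on $([-s,s]+i[-b,b])^d$;
\item[(iii)] $\im\Psi\geq\pi\alpha'$ on the part of the graph of $g$ where $\eta\leq|\xi|_\infty\leq b$;
\item[(iv)] $|\nabla\Psi|\leq C\eta^{-2}$ on $\Pi^d$, and $\re\Psi\geq1/(C\eta)$ whenever some coordinate lies in $\pm a+i[-3\eta,3\eta]$.
\end{enumerate}
The numbers $a,b,s$ can be taken to be quotients of odd integers.
\end{prop}

\begin{proof}
\emph{The potential.} Let $h_K$ be the support function of $K$. Its gradient on the unit sphere is continuous and semialgebraic, hence H\"older. Choose $s$ so small that $K$ contains $[-s,s]^d$ and all points $\nabla h_K(\theta)-s\theta$ with $|\theta|=1$. Let $|x|\leq\rho_K$ on $K$, and fix
\[
\rho_1\geq\sqrt{m\alpha/2\kappa},\quad \rho_0=\rho_K+\rho_1+1,\quad\rho_2=\rho_0+2,\quad a\geq2(\rho_K+\rho_2+1).
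\]
We shall choose $r_3$ large, then $b$ large, and then $\nu$, $r_2$, $\delta$ small, in this order. Put $r_1=\delta^{3/2}$. Let $\omega$ be the piecewise linear function with the values
\[
\rho_2,\ \rho_2,\ 0,\ 0,\ \rho_1,\ \rho_1,\ -s\qquad\text{at}\qquad 0,\ r_1,\ 2r_1,\ r_2,\ 2r_2,\ r_3,\ 2r_3 .
\]
For $r_1\leq|\xi|\leq2r_3$, let $g=h_K+\int_0^{|\xi|}\omega$. Over $\xi=r\theta$, the graph is the point
\begin{equation}\label{eq:normal}
z=\nabla h_K(\theta)+w\theta,\qquad\text{where } w=\omega(r)+ir .
\end{equation}
It lies on a complexified normal line of $K$.

Outside this annulus we interpolate. Suppose $h_1,h_2$ are homogeneous of degree one and $\chi$ is a monotone cutoff in the variable $\log|\xi|$. The gradient of $(1-\chi)h_1+\chi h_2$ is a convex combination of $\nabla h_1$ and $\nabla h_2$, plus a radial term of size $O(\chi')$. We take $\chi'$ small. For $|\xi|\geq2r_3$ we pass in this way from $h_K-s|\xi|$ to $s|\xi|_1$, up to an additive constant. There $x$ stays in a compact subset of $K$. For $|\xi|\leq r_1$ we pass from $h_K+\rho_2|\xi|$ to $a|\xi|_1$, which is reached at $|\xi|=cr_1$. There the radial term points toward the origin, and $x\cdot\xi\geq(\rho_0+1)|\xi|$. Now (i) holds. Moreover, on the whole graph,
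\begin{equation}\label{eq:signs}
x\cdot\xi\geq c|\xi|,\qquad\text{and for each $j$,}\quad x_j\xi_j\geq0\ \text{ or }\ |x_j|\leq a/2 .
\end{equation}
The constant $c$ does not depend on $r_1,r_2,r_3$.

\emph{Eigenvalues.} Let $\lambda_1(z),\dots,\lambda_m(z)$ be the zeros of $\lambda\mapsto p(1-\lambda,z)$. Their product is $p(1,z)$. They are real and simple for real $z\neq0$. Their real parts are positive for $x\in K$, and nonnegative for $x\in\overline K$.

Consider a line \eqref{eq:normal}, with $w$ arbitrary and $r=\im w>0$. For real $\lambda\leq0$, the polynomial $w\mapsto p(1-\lambda,z)$ has only real simple zeros. So no $\lambda_j$ lies in $(-\infty,0]$. Since $w=0$ is a zero of $p(1,z)$, and small negative $w$ give points of $K$, we obtain
\begin{equation}\label{eq:arg}
-\im\textstyle\sum_j\log\lambda_j\,\geq\,\pi-m\arg w .
\end{equation}
Simplicity also shows that, for real $w\geq0$, each eigenvalue $\lambda_j\leq0$ has negative derivative in $w$. By compactness we get the following for $0\leq\re w\leq\rho_2$ and small $r$, where $\lambda_1$ has the least real part:
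\begin{equation}\label{eq:eig}
\begin{gathered}
|\im\lambda_j|\leq Cr,\qquad \im\lambda_j\leq-cr\ \text{ if }\re\lambda_j\leq c,\\
|\lambda_1|\leq C|w|,\qquad\re\lambda_1\leq Cr .
\end{gathered}
\end{equation}

\emph{The function $\Psi$.} The map $\zeta\mapsto\zeta+\delta\log\zeta$ sends $\C\setminus(-\infty,0]$ conformally onto the complement of the two rays $\{\im\lambda=\pm\pi\delta,\ \re\lambda\leq\delta\log\delta-\delta\}$. It preserves the sign of the imaginary part. Let $\zeta(\lambda)$ be its inverse, and put $f=-\alpha\log\zeta+\nu/\zeta$. Then $\im f\geq0$ where $\im\lambda\leq0$. As $\delta\to0$, we have $f\to-\alpha\log\lambda+\nu/\lambda$, locally uniformly on $\C\setminus(-\infty,0]$. Define
\[
\Psi=\kappa\,z\cdot z+\sum_{j=1}^mf(\lambda_j)+\Theta+\sum_{j=1}^d\frac{\delta}{a^2+\eta-z_j^2},\qquad
\Theta=e^{\delta^{-5/4}(z\cdot z-\rho_0^2)} .
\]
Then (ii) holds for small $\nu$ and $\delta$. We check (iii). By \eqref{eq:signs}, the first term has imaginary part $\geq0$ on the graph, and each term of the last sum has imaginary part $\geq-C\delta$. The term $\Theta$ is $o(1)$ for $|\xi|\geq2r_1$. For $|\xi|\leq2r_1$ its argument lies in $[0,C\delta^{1/4}]$. There are three ranges.

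(1) Let $|\xi|\geq r_2$. Here we may replace $f$ by its limit. If $|\xi|\geq r_3$, then $\im\Psi\geq cr_3-m\alpha\pi-1$, which suffices for large $r_3$. If $r_2\leq r\leq r_3$, then \eqref{eq:arg} and \eqref{eq:eig} give
\[
\im\Psi\,\geq\,\pi\alpha-m\alpha\arg w+2\kappa r\re w+\nu\bigl(cr/|w|^2-C\bigr)-o(1).
\]
For $r\geq2r_2$ we have $m\alpha\arg w\leq m\alpha r/\rho_1\leq2\kappa r\re w$. For $r\leq2r_2$, either $\arg w$ is small, or $r/|w|^2=\sin^2(\arg w)/r$ is large. So small $\nu$ and $r_2$ give $\im\Psi>\pi\alpha'$, with a margin.

(2) Let $r_1\leq|\xi|\leq r_2$. The eigenvalues avoid the two rays, because either $x\in\partial K$ or $|\im\lambda_j|\leq C\delta^{3/2}$. By \eqref{eq:eig}, each $\im f(\lambda_j)$ is at least $-Cr$. Write $\zeta(\lambda_1)=\rho e^{-i\vartheta}$. Then
\[
cr\leq\rho\sin\vartheta+\delta\vartheta\leq Cr,\qquad\rho\cos\vartheta+\delta\log\rho\leq Cr .
\]
We have $0<\vartheta\leq\pi/2$, since either $\vartheta\leq C\delta^{1/2}$, or $\lambda_1$ is small with $\re\lambda_1\geq0$. It follows that $\rho\leq C(r+\delta|\log\delta|)$ and $\sin\vartheta\geq cr/(\rho+\delta)$. Hence
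\[
\im f(\lambda_1)\,\geq\,\frac{c\nu r}{(r+\delta|\log\delta|)^2}\,\geq\,c'\nu\min\bigl(r_2^{-1},\ \delta^{-1/2}|\log\delta|^{-2}\bigr).
\]
This is as large as we please.

(3) Let $0<|\xi|\leq r_1$. Here $|\im\lambda_j|\leq C|\xi|$. For bounded $\lambda$ with $|\im\lambda|\leq\delta$, we have $|\arg\zeta|\leq1$ and $|\zeta|\geq e^{-C/\delta}$. So $|\im f(\lambda_j)|\leq e^{C'/\delta}|\xi|$. On the other hand, $\im\Theta\geq|\xi|\exp(\delta^{-5/4})$. The sum of these contributions is positive, and it is large for $|\xi|\geq\delta^2$. If $|\xi|\leq\delta^2$, then some coordinate equals $\pm(a+i|\xi|_\infty)$. For $|\xi|_\infty\geq\eta$, its term in the last sum has imaginary part at least $c\delta/|\xi|_\infty\geq c/\delta$.

All eigenvalues that occur in (ii) and (iii) lie in a compact subset of the domain of $f$, independent of $\eta$. That domain is simply connected. By Runge's theorem, we may replace $f$ by a real polynomial. Then $\sum_jf(\lambda_j)$ is a polynomial in $z$, so $\Psi$ is holomorphic near $\Pi^d$. Only the last sum depends on $\eta$. Its terms have positive real part on $\Pi^d$, and (iv) follows.
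\end{proof}

\section{Grids and Squares}\label{sec4}

Let $k=\mathbb F_2$. For a finite-dimensional algebra $B$, we write $D(B)$ for the bounded derived category of finite-dimensional modules. A \emph{stability condition} $\sigma=(Z,\cP)$ on $D(B)$ consists of a homomorphism $Z:K_0(B)\to\C$ and subcategories $\cP(\phi)$ of \emph{semistable objects of phase} $\phi\in\R$ \cite{Bri}. One requires $Z(E)\in\R_{>0}e^{i\pi\phi}$ for $0\neq E\in\cP(\phi)$, and $\cP(\phi+1)=\cP(\phi)[1]$, and $\Hom(\cP(\phi),\cP(\phi'))=0$ for $\phi>\phi'$. Every object must be an iterated extension of semistable objects with decreasing phases, its \emph{HN factors}. We always impose the support property $\|[E]\|\leq C|Z(E)|$ for semistable $E$.

The \emph{phases} of an object are those of its HN factors $E_j$. Its \emph{mass} is $\ms(E)=\sum|Z(E_j)|$. The objects with phases in an interval $I$ form the category $\cP I$. Each $\cP(\phi,\phi+1]$ is the heart of a bounded t-structure. For a homomorphism $U:K_0(B)\to\C$, put $\|U\|_\sigma=\sup|U(E)|/\ms(E)$. The \emph{distance} of two stability conditions is the supremum of the changes in the highest and lowest phases of objects. We use two facts.

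\begin{enumerate}
\item[(S1)] If $\|Z'-Z\|_\sigma=\epsilon$ is below an absolute constant, then there is a stability condition with central charge $Z'$ at distance $O(\epsilon)$ from $\sigma$. Two stability conditions with the same central charge and distance less than $1$ are equal \cite[Theorem 7.1, Lemma 6.4]{Bri}.
\item[(S2)] For a triangle $F\to E\to G$ we have $\ms(E)\leq\ms(F)+\ms(G)$ \cite[Proposition 3.3]{Ike}.
\end{enumerate}

In the \emph{standard} stability condition, all modules have phase $0$ and $Z=\dim$. Ours will be connected to the standard one by paths, so they are at finite distance from it. Their truncation functors therefore extend to unbounded complexes with finite-dimensional cohomology groups.

We now define the algebra of a grid. Let $\Pi$ be a rectangle centered at $0$, with sides at least $3$ and corners in $(\Z+\frac12)+i(\Z+\frac12)$. The points of this set in $\Pi$ are called \emph{punctures}. We order them row by row, from the bottom to the top. Rows below the real axis run from right to left, and rows above it run from left to right. A \emph{gap} is a pair of consecutive punctures. The gaps before and after $P$ are denoted $P^-$ and $P^+$.

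Our quiver has the gaps as vertices. An interior puncture contributes two arrows $u:P^-\to P^+$ and $v:P^+\to P^-$, with the relations $uv=vu=0$. A puncture on the right side of $\Pi$ contributes only $v$. Every other boundary puncture contributes only $u$. The first and last punctures contribute nothing. Let $A_0$ be the resulting algebra. Missing gaps and arrows are treated as zero.

Each unit edge $e$ from $P$ to $Q>P$ defines a module. It has $k$ in the gaps between $P$ and $Q$. At intermediate punctures to the left of $e$ we put $(u,v)=(1,0)$, and at those to the right we put $(u,v)=(0,1)$. Define $\beta(e)\in\{-\frac12,0,\frac12\}$ by $(Q-P)/i=e^{i\pi\beta(e)}$. A simple module is either a horizontal edge, or it differs from a vertical edge by horizontal edges. So the edges generate $D(A_0)$.

For $E\in D(A_0\otimes B)$ and a puncture $P$, let $\partial_PE$ be the total complex of
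\[
\cdots\longrightarrow E_{P^-}\xrightarrow{\ u\ }E_{P^+}\xrightarrow{\ v\ }E_{P^-}\longrightarrow\cdots,
\]
with $E_{P^+}$ in degree $0$. For interior $P$ this is $2$-periodic. For boundary $P$ we keep only the two terms joined by the arrow. In both cases we put $[\partial_PE]=[E_{P^+}]-[E_{P^-}]\in K_0(B)$. These classes determine $[E]$, and their sum is zero.

Let $e$ have endpoints $P$ and $Q$, in either order. Choose $j$ so that $\partial_Pe[j]$ has $k$ in degree $0$. The \emph{direction} of $e$ at $P$ is $\beta_{P,e}=\beta(e)+j$. It satisfies $(Q-P)/i=e^{i\pi\beta_{P,e}}$. For interior $P$ it is defined modulo $2$. For boundary $P$, the functor $\partial_P$ has a left adjoint $\ell_P$ and a right adjoint $r_P$. They tensor with the shifted boundary edges at $P$ of smallest and largest direction. Indeed, the arrow at $P$ gives a map between two projectives, and one between two injectives, whose cones are these edges up to shift.

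A unit square $\tau\subset\Pi$ has its own algebra $A_\tau$, of Dynkin type $A_3$. It is formed from the four ordered vertices, with $u$ at a middle vertex on the left and $v$ at one on the right. There is an exact functor
\[
\iota_\tau:D(A_\tau\otimes B)\longrightarrow D(A_0\otimes B)
\]
that fills in the intermediate punctures as we did for edges. At a vertex $P$, the square \emph{occupies} an interval $[\beta,\beta+\frac12]$ of directions. For interior $P$ this interval is defined modulo $2$, and we choose a representative. The square has its own functors $\partial_P,\ell_P,r_P$. We normalize them by an even shift, so that $\ell_P$ and $r_P$ are the sides of direction $\beta$ and $\beta+\frac12$. The Nakayama functor $\Se$ of $A_\tau$ satisfies $\Se\ell_P=r_P$. Let $\iota_\tau^*$ and $\iota_\tau^!$ be the left and right adjoints of $\iota_\tau$. Their values may be unbounded.

\begin{lem}\label{lem:serre}
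For $E\in D(A_0\otimes B)$ there is a natural triangle
\begin{equation}\label{eq:serre}
\Se\,\iota_\tau^*E[-1]\longrightarrow\iota_\tau^!E\longrightarrow\bigoplus_{P\in\tau}r_P\partial_PE .
\end{equation}
\end{lem}

\begin{proof}
Let $M$ be an $A_0$-module. By the standard resolution of a monomial algebra \cite{Bar}, $\RHom_{A_0}(M,E)$ is computed by the following complex $\mathsf H(M,E)$. In degree $0$ it is the sum of $\Hom_k(M_\gamma,E_\gamma)$ over all gaps $\gamma$. In degree $j>0$ it is the sum of $\Hom_k(M_\gamma,E_{\gamma'})$ over all paths $\gamma\to\gamma'$ of length $j$ that use the arrows of a single puncture.

Let $\mathsf H_P(M,E)$ be the Hom complex from $\partial_PM$ to $\partial_PE$, with periodic maps if $P$ is interior. The sum of these complexes agrees with $\mathsf H(M,E)$ in positive degrees. In degree $0$ it contains each gap twice. The diagonal embedding and the trace pairing give an exact sequence of complexes
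\[
0\to\mathsf H(M,E)\to\textstyle\bigoplus_P\mathsf H_P(M,E)\to\mathsf H(E,M)^*\to0 .
\]
It is natural in $M$ and $E$. Take $M=\iota_\tau A_\tau$. The three terms become $\iota_\tau^!E$, $\bigoplus_{P\in\tau}r_P\partial_PE$ and $\Se\iota_\tau^*E$.
\end{proof}

We first construct stability conditions for one square.

\begin{lem}\label{lem:square}
Let $\sigma=(Z,\cP)$ move along a path that starts at the standard stability condition on $D(B)$. There is a path of stability conditions $\sigma^\sq$ on $D(A_\tau\otimes B)$, with central charge $Z^\sq(T)=\sum_{P\in\tau}iP\cdot Z(\partial_PT)$, such that:
\begin{enumerate}
\item[(a)] $\ell_P$, $r_P$ and $\Se$ preserve semistability, and they raise phases by $\beta$, $\beta+\frac12$ and $\frac12$ respectively;
\item[(b)] if $T\in\cP^\sq(\phi)$, then $\partial_PT\in\cP[\phi-\beta-\frac12,\phi-\beta]$ and $\sum_P\ms(\partial_PT)\leq2|Z^\sq(T)|$.
\end{enumerate}
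\end{lem}

\begin{proof}
For $B=k$ we start from the stability condition of type $A_3$ whose stable objects are the shifts of the four sides and the two diagonals. After reflection functors, one of its hearts is a module category. HN filtrations are preserved by endomorphisms. Hence, for any $B$ and standard $\sigma$, we obtain $\sigma^\sq$ by ignoring the action of $B$. It satisfies (a).

The statement on $\ell_P$ and $r_P$ implies the phase bound in (b), by adjunction. Move the center of $\tau$ to $0$. Then $iP$ has modulus $1/\sqrt2$ and argument $\pi(\beta+\frac14)$. So each HN factor of each $\partial_PT$ contributes to $Z^\sq(T)$ with a phase within $\frac14$ of $\phi$. This proves the mass bound. By that bound and (S1), we can follow the path for a uniform time, and $\ell_P$ keeps its property up to a small error. The phase bound in (b) then also holds up to a small error.

We claim that the error is zero. Let $X$ be semistable of phase $\psi$. Consider the triangle $F\to\ell_PX\to G$, where $F$ is the top HN factor. If $Q$ is a vertex off the side $\ell_P$, then $\partial_QG\cong\partial_QF[1]$. The phases of $\partial_QF$ and $\partial_QG$ lie in a common interval of length less than $1$, so both objects vanish. Thus $[F]=[\ell_P\partial_PF]$. The triangle $\partial_PF\to X\to\partial_PG$ is a short exact sequence in a heart of $\sigma$. So $Z(\partial_PF)$ has phase at most $\psi$, and $F$ has phase at most $\psi+\beta$. Hence $\ell_PX$ is semistable. Each $r_P$ is a shift of some $\ell_Q$, so the claim follows.

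Finally, $Z^\sq\circ\Se=iZ^\sq$. The assertion on $\Se$ holds at the start, and it persists by the uniqueness in (S1).
\end{proof}

\section{Integrals as Central Charges}\label{sec5}

We now glue the squares, allowing the stability condition on $D(B)$ to vary slowly from one square to the next. In this section, $\epsilon$ is below a small absolute constant. All implied constants are independent of $\Pi$ and $B$.

\begin{defn}
An \emph{$\epsilon$-family} consists of a stability condition $\sigma_\tau=(Z_\tau,\cP_\tau)$ on $D(B)$ for each square, together with $\sigma_\tau^\sq$ as in Lemma~\ref{lem:square}, and a homomorphism $W_P:K_0(B)\to\C$ for each puncture. If two squares meet, then $\sigma_\tau$ and $\sigma_{\tau'}$ must have distance at most $\epsilon$, and $\|Z_{\tau'}-Z_\tau\|_{\sigma_\tau}\leq\epsilon$. For $P,Q\in\tau$ we require
\[
\bigl\|\,W_Q-W_P-\tfrac{Q-P}{i}Z_\tau\,\bigr\|_{\sigma_\tau}\leq\epsilon .
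\]
Put $Z_W(E)=-\sum_PW_P[\partial_PE]$. By (S1), $\sigma_\tau^\sq$ has a deformation $\tilde\sigma_\tau$, at distance $O(\epsilon)$, with central charge $Z_W\circ\iota_\tau$. A stability condition $(Z_W,\cP)$ on $D(A_0\otimes B)$ is \emph{adapted} if each $\iota_\tau$ maps $\tilde\sigma_\tau$-semistable objects of phase $\phi$ into $\cP(\phi)$. It is \emph{nearly adapted} if they are mapped into $\cP[\phi-\epsilon,\phi+\epsilon]$.
\end{defn}

\begin{exmp}\label{ex:start}
Let each $\sigma_\tau$ be standard. Put $W_P=(P'/i)\dim$, where $P'=P+i\epsilon'\sgn(\im P)\re P$ and $\epsilon'>0$ is tiny. The heights of the points $P'$ increase along our order. So $\re Z_W>0$ on nonzero modules, and this defines a stability condition. It is adapted. To see this we may ignore $B$. A side or diagonal of a square is a module supported on an interval of gaps. Its submodules are sums of subintervals. Each of these starts at the initial point or to the left of the segment, and it ends at the final point or to the right of the segment. Therefore proper submodules have smaller phase.
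\end{exmp}

The next lemma cuts a semistable object into local pieces whose central charges cannot cancel. We write $W_e=\frac12(W_P+W_Q)$ for the edge $e=PQ$. The side $\ell_P$ of $\tau$ is denoted $e(P,\tau)$.

\begin{lem}\label{lem:local}
Let $(Z_W,\cP)$ be nearly adapted, and let $E\in\cP[\phi-\epsilon,\phi+\epsilon]$. There are objects $Y_\tau\in D(A_\tau\otimes B)$, and objects $D_{P,e}\in D(B)$ for $P\in e$, such that
\begin{equation}\label{eq:rel}
\sum_{e\ni P}[D_{P,e}]=[\partial_PE],\qquad [D_{P,e}]+[D_{Q,e}]=[\partial_PY_\tau]+[\partial_QY_{\tau'}] .
\end{equation}
Here $e=e(P,\tau)=e(Q,\tau')$, and a missing square contributes zero. Moreover,
\begin{equation}\label{eq:mass}
\sum_\tau\ms(Y_\tau)+\sum_{P,e}\ms(D_{P,e})\,\leq\,C\,|Z_W(E)| ,
\end{equation}
where the masses refer to $\sigma_\tau^\sq$, and to $\sigma_\tau$ for a square containing $e$.
\end{lem}

\begin{proof}
By adjunction, the $\sigma_\tau^\sq$-phases of $\iota_\tau^!E$ are at most $\phi+O(\epsilon)$. Those of $\iota_\tau^*E$ are at least $\phi-O(\epsilon)$. So those of $\Se\iota_\tau^*E[-1]$ are at least $\phi-\frac12-O(\epsilon)$. Let $\cH^0$ denote cohomology in the heart $\cP_\tau^\sq(\phi-\frac34,\phi+\frac14]$. We define $Y_\tau$ as the image of
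\[
\cH^0(\Se\iota_\tau^*E[-1])\longrightarrow\cH^0(\iota_\tau^!E).
\]
Its phases lie in $[\phi-\frac12,\phi]$, up to $O(\epsilon)$. Let $\partial_P^\tau E$ be the truncation of $\partial_PE$ to the $\sigma_\tau$-phases $\leq\phi-\beta-\frac14$, where $\tau$ occupies $[\beta,\beta+\frac12]$ at $P$. The long exact sequence of \eqref{eq:serre} gives a triangle
\begin{equation}\label{eq:Y}
Y_\tau\longrightarrow\iota_\tau^!E\longrightarrow\bigoplus_{P\in\tau}r_P\partial_P^\tau E .
\end{equation}

Let $e$ be an edge at $P$. Let $\tau'$ and $\tau$ be the squares just before and just after $e$, in the order of increasing directions. We define $D_{P,e}$ by the triangle
\[
D_{P,e}\longrightarrow\partial_P^{\tau'}E\longrightarrow\partial_P^\tau E .
\]
If $\tau'$ is missing, the middle term is $\partial_PE$. If $\tau$ is missing, the last term is $0$. The phases of $D_{P,e}$ are within $\frac14+O(\epsilon)$ of $\phi-\beta_{P,e}$. For boundary edges this uses the adjoints of $\partial_P$. The objects $D_{P,e}$ are consecutive slices of $\partial_PE$. They fill all of it, or one full period. This gives the first identity in \eqref{eq:rel}.

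Apply $\partial_P$ to \eqref{eq:Y}. With $e=PQ$ suitably shifted, we find that $\partial_PY_\tau$ is the fiber of the natural map
\[
\RHom_{A_0}(e,E)\longrightarrow\partial_P^\tau E\oplus\partial_Q^\tau E[j],
\]
where $j$ is odd. Likewise, an odd shift of $\partial_QY_{\tau'}$ is the fiber of the same map with $\tau'$ in place of $\tau$. If $\tau'$ is missing, that map is the adjunction isomorphism onto $\partial_PE$. Compare both with the fiber of the map to $\partial_P^\tau E\oplus\partial_Q^{\tau'}E[j]$. Its class equals $[\partial_PY_\tau]-[D_{Q,e}]$, and it also equals $[D_{P,e}]-[\partial_QY_{\tau'}]$. This is the second identity.

From \eqref{eq:rel} we obtain, for any collection of homomorphisms $W_P$,
\begin{equation}\label{eq:sum}
Z_W(E)=\sum_{P,e}(W_e-W_P)(D_{P,e})-\sum_\tau\sum_{P\in\tau}W_{e(P,\tau)}(\partial_PY_\tau).
\end{equation}
For our family, the term of $(P,e)$ is $\frac12e^{i\pi\beta_{P,e}}Z_\tau(D_{P,e})+O(\epsilon)\ms(D_{P,e})$. If $\tau$ is centered at $0$, then $e(P,\tau)$ has the midpoint $\frac{1+i}2P$. So, by Lemma~\ref{lem:square}(b), the term of $\tau$ is $\frac{1+i}2Z_\tau^\sq(Y_\tau)+O(\epsilon)\ms(Y_\tau)$. In both main terms, every HN factor contributes with a phase within $\frac14+O(\epsilon)$ of $\phi$. Taking the real part of $e^{-i\pi\phi}Z_W(E)$ yields \eqref{eq:mass}.
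\end{proof}

\begin{lem}\label{lem:adapted}
A nearly adapted stability condition is adapted.
\end{lem}

\begin{proof}
We first compute $\iota_{\tau'}^!\iota_\tau T$. The complex $\partial_P\iota_\tau T$ is zero for $P\notin\tau$. For $P\in\tau$ it is a sum of even shifts of $\partial_PT$, one for each real interval that $\tau$ occupies at $P$. Let $S_PT$ be the sum of those whose interval comes strictly after the chosen interval of $\tau'$. We claim that the natural map
\begin{equation}\label{eq:claim}
\iota_{\tau'}^!\iota_\tau T\longrightarrow\bigoplus_{P\in\tau'}r_PS_PT
\end{equation}
is an isomorphism for $\tau'\neq\tau$, and that its fiber is $T$ for $\tau'=\tau$.

In the second case the unit of adjunction lifts to the fiber, because a side has no self-extensions of negative degree. All our functors and maps come from bimodules. So it suffices to check the claim when $B=k$ and $T$ is a side $e$. Apply Lemma~\ref{lem:local} to $e$ in Example~\ref{ex:start}. The two terms of \eqref{eq:sum} that belong to $e$ already add up to $Z_W(e)$. Hence all $Y_{\tau'}$ vanish. Now \eqref{eq:Y} gives the claim for $\tau'\neq\tau$. For $\tau'=\tau$ it exhibits one further summand, namely $e$ itself, as required.

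Now let $T$ be $\tilde\sigma_\tau$-semistable of phase $\phi$, and put $E=\iota_\tau T$. For $\tau'\neq\tau$, Lemma~\ref{lem:square}(b) shows $S_PT=\partial_P^{\tau'}E$, so $Y_{\tau'}(E)=0$. For $\tau'=\tau$, the target of \eqref{eq:claim} has phases at most $\phi-\frac32+O(\epsilon)$, so $\cH^0(\iota_\tau^!E)=T$.

Let $F\to E\to G$ be the triangle of the top HN factor. All three objects lie in $\cP[\phi-\epsilon,\phi+\epsilon]$. Hence $\cH^0(\iota_{\tau'}^!F)\to\cH^0(\iota_{\tau'}^!E)$ is injective for every $\tau'$. Let $\tau'\neq\tau$. Then $Y_{\tau'}(F)=0$. By \eqref{eq:Y}, $\cH^0(r_P\partial_PF)$ is a subobject of $\cH^0(r_P\partial_PE)$ for $P\in\tau'$. Suppose that the side $e=r_P$ of $\tau'$ is not a side of $\tau$. Then the latter object has phases at most $\phi-\frac12+O(\epsilon)$. So does the former, and therefore $D_{P,e}(F)=0$. This covers all pairs $(P,e)$ with $e\not\subset\tau$, except for one endpoint of each boundary edge. There \eqref{eq:rel} gives $[D_{P,e}(F)]=0$, so again $D_{P,e}(F)=0$.

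Put $T'=\cH^0(\iota_\tau^!F)\subset T$. By \eqref{eq:Y} and the vanishing just proved,
\[
[T']=[Y_\tau(F)]+\sum_{P\in\tau}[r_PD_{P,r_P}(F)] .
\]
With \eqref{eq:rel} this gives $[\partial_P\iota_\tau T']=[\partial_PF]$ for all $P$. Hence $Z_W(F)=Z_W(\iota_\tau T')$. Both $T'$ and $T/T'\subset\cH^0(\iota_\tau^!G)$ have phases in $(\phi-\frac34,\phi+O(\epsilon)]$. So $T'$ is also a subobject of $T$ in a heart of $\tilde\sigma_\tau$. As $T$ is semistable, $F$ has phase at most $\phi$. This means $E\in\cP(\phi)$.
\end{proof}

We can now integrate over complexes. A simple module of $A_0^{\otimes d}$ is a $d$-tuple of gaps. It defines a product of $d$ oriented segments in $\Pi^d$. For a holomorphic function $\psi$ near $\Pi^d$, let $\int_E\psi$ be the additive function of $E$ whose value on a simple module is the integral of $i^{-d}\psi\,dz$ over that product. A \emph{cell} is a tensor product $e_1\otimes\cdots\otimes e_d$ of edges. By Cauchy's theorem, integration over a cell has its usual meaning.

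Complex conjugation reverses the order of the punctures. Combined with the linear dual, it defines a duality $\DD$ on $D(A_0^{\otimes d})$. We write $\partial_P^{(j)}$ for the functor $\partial_P$ in the $j$th factor.

\begin{thm}\label{thm:stab}
For each $d$ there are constants $c_d,C_d>0$ with the following property. Let $\Psi$ be holomorphic near $\Pi^d$, with $\gamma:=\sup|\nabla\Psi|\leq c_d$. Then $D(A_0^{\otimes d})$ has a stability condition $\sigma(\Psi)$, continuous in $\Psi$, such that $Z(E)=\int_Ee^\Psi$ and:
\begin{enumerate}
\item[(a)] $|\int_E\psi e^\Psi|\leq C_d\sup|\psi|\cdot\ms(E)$ for all holomorphic $\psi$.
\item[(b)] The phases of a cell are within $C_d\gamma$ of $\sum_j\beta(e_j)+\im\Psi(z)/\pi$, for any point $z$ of the cell.
\item[(c)] If $E\neq0$, then $\ms(E)\geq c_d\min|e^\Psi|$. If $\partial_P^{(j)}E\neq0$ for a boundary puncture $P$, then the minimum can be restricted to $\{z_j=P\}$.
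\item[(d)] If $\Psi(\bar z)=\overline{\Psi(z)}$, then $\DD\cP(\phi)=\cP(-\phi)$.
\end{enumerate}
\end{thm}

\begin{proof}
We use induction on $d$. We also show that $\sigma(0)$ is joined to the standard stability condition by a \emph{symmetric} path, meaning that $Z(\DD E)=\overline{Z(E)}$ along it. For $d=0$ we give $k$ the phase $\im\Psi/\pi$. Let $d\geq1$ and $B=A_0^{\otimes(d-1)}$.

Suppose that $\sigma$ is adapted to an $\epsilon$-family. By \eqref{eq:mass} and \eqref{eq:sum}, any homomorphisms $U_P:K_0(B)\to\C$ satisfy
\begin{equation}\label{eq:norm}
\|Z_U\|_\sigma\,\leq\,C\max_\tau\max_{P,Q\in\tau}\|U_Q-U_P\|_{\sigma_\tau}.
\end{equation}
So (S1) deforms $\sigma$ over a neighborhood of the family whose size does not depend on $\sigma$. Small deformations are nearly adapted, and hence adapted by Lemma~\ref{lem:adapted}. Adapted stability conditions therefore continue uniquely along paths and homotopies of $\epsilon$-families.

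Begin with Example~\ref{ex:start}. It is joined to the standard stability condition by linear interpolation of the central charges. Move each $P'$ back to $P$. Then move all $\sigma_\tau$ together along the symmetric path to $\sigma(0)$ on $D(B)$, with $W_P=(P/i)Z_\tau$. This defines $\sigma(0)$ in dimension $d$, along with a symmetric path. For general $\Psi$, let $w_\tau$ be the center of $\tau$, and put
\[
\sigma_\tau=\sigma\bigl(\Psi(\cdot,w_\tau)\bigr),\qquad W_P(X)=\int_0^P\frac{dw}{i}\int_Xe^{\Psi(\cdot,w)} .
\]
By (a) in dimension $d-1$ and (S1), this is an $\epsilon$-family with $\epsilon=O(C_{d-1}\gamma)$. The functions with $\gamma\leq c_d$ form a convex set. Continuation over this set defines $\sigma(\Psi)$.

Part (a) follows from \eqref{eq:norm}. Part (b) follows from adaptedness and Lemma~\ref{lem:square}(a). For (d), extend the symmetric path by $\sigma(t\Psi)$, $0\leq t\leq1$. This path and its dual have the same starting point and the same central charges, so they coincide.

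In (c) we may assume that $E$ is semistable. If $E\neq0$, then some $D_{Q,e}$ or $\partial_QY_\tau$ is nonzero. If $\partial_P^{(d)}E\neq0$, then some $D_{P,e}$ is nonzero. Finally, suppose that $j<d$ and that $\partial_P^{(j)}$ kills all $D_{Q,e}$ and all $\partial_QY_\tau$. Then it kills every $\iota_\tau^!E$, by \eqref{eq:Y}. Since the edges generate, it kills $E$. In each case, the bound follows from \eqref{eq:mass} and induction.
\end{proof}

\section{Semistable Reduction}\label{sec6}

So far, a chain cannot move across an interior puncture. We now remove this restriction. Let $R=k[[t]]$ and $\KK=k((t))$. Let $A$ be the $R$-algebra with the same quiver as $A_0$ and the relations $uv=vu=t$ at the interior punctures. It is free over $R$, with the monotone paths as a basis, and $A/tA=A_0$. In $A_\KK=A\otimes_R\KK$ the interior arrows are invertible. So $A_\KK$ is Morita equivalent to a path algebra of type $A$ that sees only the boundary punctures.

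A \emph{model} is a bounded complex $E$ of finitely generated $A^{\otimes d}$-modules. It has a generic fiber $E_\KK$ and a reduction $\bar E=E\otimes^{\mathbf L}_Rk$. Every object of $D(A_\KK^{\otimes d})$ has a model. Fix $\sigma(\Psi)=(Z,\cP)$ as in Theorem~\ref{thm:stab}. Put $Z(E_\KK)=Z(\bar E)$. This depends only on the dimension vector.

\begin{prop}\label{prop:langton}
The generic fibers of models with reduction in $\cP(\phi)$ are the semistable objects of phase $\phi$ of a stability condition on $D(A_\KK^{\otimes d})$. For every model $E$, we have $\ms(E_\KK)\leq\ms(\bar E)$, and the phases of $E_\KK$ lie between the extreme phases of $\bar E$.
\end{prop}

\begin{proof}
The space $\Hom(E,E')\otimes_Rk$ embeds into $\Hom(\bar E,\bar E')$. By Nakayama's lemma, the vanishing of $\Hom$ passes from reductions to generic fibers. It remains to construct HN filtrations that satisfy the two bounds.

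Let $F\to\bar E\to G$ be the triangle of the top HN factor. Regard $G$ as a complex of $A^{\otimes d}$-modules, and let $E'$ be the fiber of $E\to G$. Then $E'_\KK=E_\KK$. The reduction of $G$ is an extension of $G$ by $G[1]$. So there is a triangle
\[
G\longrightarrow\bar E'\longrightarrow F,
\]
and the map $\bar E'\to\bar E$ factors through $F$. By (S2), the mass of the reduction does not increase. Its interval of phases does not grow. If the top factor $F'$ of $\bar E'$ has the same phase $\phi$ as $F$, then $F'\to F$ is injective in $\cP(\phi)$, because $G$ has smaller phases.

Repeat this step. By the support property, the pair $(\phi,|Z(F)|)$ takes only finitely many values. It does not increase in the lexicographic order. So it is eventually constant, and from then on each map $F'\to F$ is an isomorphism. Rename the model at that stage $E$. Let $\mathcal F$ be the homotopy limit of the tower $\cdots\to E''\to E'\to E$. Since $k$ is a perfect $R$-module, reduction commutes with this limit. Thus $\bar{\mathcal F}=F$. The complex $\mathcal F$ is derived $t$-complete, and its reduction has finite-dimensional total cohomology. Hence $\mathcal F$ is a model.

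The cone of $\mathcal F\to E$ is a model with reduction $G$. Its phases are smaller than $\phi$, and its mass is $\ms(\bar E)-|Z(F)|$. The masses of nonzero objects are bounded away from $0$. So we can conclude by induction on the mass.
\end{proof}

Parts (c) and (d) of Theorem~\ref{thm:stab} remain valid over $\KK$. For (c), apply Nakayama's lemma to models of the HN factors. For (d), use the $R$-linear dual.

Our last tool expresses that a graph loses at most $\pi/2$ of phase per variable. A \emph{box} is a choice of one row of punctures in each factor. It contains the $d$-tuples of gaps adjacent to punctures in these rows. Suppose that each box is given intervals $J_1,\dots,J_d\subset\R$. We call an $A_0^{\otimes d}$-module \emph{confined} by these intervals if the following holds in each box, for each $j$. In the $j$th factor, $u$ is invertible at all punctures to the left of $J_j$, and $v$ is invertible at all punctures to the right of $J_j$.

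\begin{lem}\label{lem:confined}
A confined module $M$ is an iterated extension of shifted cells $e_1\otimes\cdots\otimes e_d[l]$ with $\sum_j\beta(e_j)+l\geq-d/2$. For each of these cells, there is a box that meets the support of $M$ and has the following property. Each $e_j$ is within bounded distance of the part of the $j$th row that lies over the convex hull of the intervals $J_j$ of this box and its neighbors.
\end{lem}

\begin{proof}
Enlarge all intervals by one puncture on each side. In the first factor, consider a row above the real axis, other than the top row. For a gap $\gamma$ of this row, let $M'_\gamma\subset M_\gamma$ be the image of the first gap under the arrows $u$. Let $M''_\gamma$ be the image of the last gap under the arrows $v$. Note that $v$ kills $M'$ and $u$ kills $M''$. So $M'\cap M''$ is a submodule of $M$, and $M/(M'+M'')$ is a quotient module. Both are supported strictly inside the row. The remaining subquotient agrees with $M$ outside the row. It splits into a part attached to the first gap and a part attached to the last gap. For rows below the real axis we use the dual construction.

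All these pieces are confined. In the first factor, this holds because $M'=M$ and $M''=0$ to the left of $J_1$, and vice versa to the right. In the other factors it holds because the construction is functorial in the restriction of $M$ to the row. We cut in this way along all rows except the top and bottom ones, and then we do the same in the other factors. Each final piece is supported strictly inside two consecutive rows in each factor. It is confined by constant intervals $J_j^*$, namely the convex hulls over the boxes involved.

The modules with this support and confinement form an abelian category. It is the module category obtained by contracting the invertible arrows. Its simple objects are tensor products of modules that join two consecutive punctures among those over $J_j^*$. Such a module is either an edge, or it connects the two rows. Above the real axis, the connecting module is the quotient of a vertical edge by horizontal edges with $\beta=-\frac12$. Below the axis, it is the kernel of a map from a vertical edge onto an extension of horizontal edges with $\beta=\frac12$. In all cases it is an extension of objects $e[l]$ with $|\beta(e)+l|\leq\frac12$.
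\end{proof}

\section{Positivity}\label{sec7}

We now combine the barrier with the stability condition.

\begin{proof}[Proof of Theorem~\ref{thm:gauss}]
Take $s,b,a,g,\Psi$ from Proposition~\ref{prop:barrier}, with $\varepsilon\leq1$. We use a grid of mesh $h$ on $\Pi$, such that $a,b,s\in h(\Z+\frac12)$. We take $h$ comparable to $\eta^{N}$, where $N$ is a large constant, and we let $\eta\to0$. By (iv), Theorem~\ref{thm:stab} applies after rescaling, with $\gamma\to0$. Proposition~\ref{prop:langton} then gives a stability condition on $D(A_\KK^{\otimes d})$. We normalize its central charge to be the integral of $i^{-d}e^\Psi dz$ in the original coordinates.

For boundary punctures $P<Q$, let $[P,Q]$ be the $A_\KK$-module that has $\KK$ in the gaps between them, with all arrows between these gaps nonzero. Choose a row of height $\eta'\in[2\eta,3\eta]$. We consider the modules
\[
\begin{aligned}
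L_+&=[-s-ib,\ s+ib]^{\otimes d},&\qquad V&=[-s-ib,\ -s+ib]^{\otimes d},\\
L_-&=[s-ib,\ -s+ib]^{\otimes d},&\qquad U&=[-a-i\eta',\ a+i\eta']^{\otimes d}.
\end{aligned}
\]
The orientation of the boundary arrows gives maps
\[
U\hookrightarrow L_+\twoheadrightarrow V\hookrightarrow L_- .
\]
Let $\theta:L_+\to L_-$ be the composite. We have $\DD L_+=L_-$, and $\theta$ is self-dual. Let $o$ be the $d$-tuple of gaps on the real axis. All three maps are isomorphisms of one-dimensional spaces at $o$.

\emph{Step 1: masses.} Each factor of $V$ has a model that passes just to the right of the column $x=-s$. Its reduction is an extension of the vertical edges in that column. The factors of $L_\pm$ differ from those of $V$ by the horizontal edges in $[-s,s]\pm ib$. By (ii), we have $|e^\Psi|\leq Ce^{-\kappa|\xi|^2}$ on all products of these edges. Theorem~\ref{thm:stab}(b) and (S2) now give
\begin{equation}\label{eq:small}
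\ms(L_\pm)\leq Cb^d,\qquad \ms(\operatorname{cone}\theta)+|Z(L_+)-Z(V)|\leq Cb^de^{-\kappa b^2}.
\end{equation}
Here $C$ does not depend on $b$, $\varepsilon$ or $\eta$.

\emph{Step 2: all phases of $L_+/U$ exceed $-\frac12$.} We build a model from the potential $g$. Let $n_0=2a/h-1$ be the number of interior punctures in an inner row. The gaps between rows correspond to heights in $h\Z$. On $d$-tuples of such gaps, put
\[
f(\xi)=\frac{n_0}{2ah}\Bigl(g(\xi)-a\sum_j\xi_j\Bigr).
\]
By (i), $f$ drops across each row by an amount in $[0,n_0]$. We extend $f$ to all gaps, one factor after another. Let $f_-$ and $f_+$ be the values before and after an inner row. At a gap of this row that comes after $l$ of its interior punctures, we take
\[
\min(f_-,\,f_++n_0-l)\ \text{ above the axis},\qquad\max(f_+,\,f_--l)\ \text{ below the axis}.
\]
Along the top and bottom rows we keep $f$ constant. Finally we round $f$ up to an integer.

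In the $j$th factor, $f$ now drops by $0$ or $1$ at each puncture. For a box, let $J_j$ be the smallest interval containing the values of $\partial_jg$ on the corresponding cube of heights, enlarged by $2h$. At interior punctures the drop is $0$ to the left of $J_j$, and it is $1$ to the right of $J_j$. Indeed, these properties are preserved by $\min$, $\max$ and rounding.

Place the module $t^fR$ at each point in the support of $L_+/U$. Let the interior arrows $v$ act by $t$, and let all other arrows act by $1$. This is a model of $L_+/U$. Its reduction is confined by the intervals $J_j$. Here we use (i): the punctures $\pm(s+ib)$ and $\pm(a+i\eta')$, at which the support ends, lie over $J_j$ in the relevant boxes.

By Lemma~\ref{lem:confined} and H\"older continuity, the reduction is an extension of shifted cells that lie within distance $O(h^c)$ of the part of the graph where $\eta\leq|\xi|_\infty\leq b$. For large $N$, properties (iii) and (iv) give $\im\Psi\geq\pi\alpha'-o(1)$ on these cells. By Theorem~\ref{thm:stab}(b), all their phases are at least
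\[
\alpha'-d/2-o(1)\,>\,-1/2 .
\]
Step 2 now follows from Proposition~\ref{prop:langton}.

\emph{Step 3: the rank one argument.} Let $F\to L_+$ be the part of $L_+$ with phases $\geq\frac12$. Let $L_-\to G$ be the part of $L_-$ with phases $\leq-\frac12$. The duality $\DD$ exchanges these two maps. We claim that both composites
\begin{equation}\label{eq:two}
F\to L_+\xrightarrow{\ \theta\ }L_-\qquad\text{and}\qquad L_+\xrightarrow{\ \theta\ }L_-\to G
\end{equation}
are zero.

Let $P$ be a boundary puncture with $|\im P|\leq3\eta$. If $\partial_P^{(j)}G\neq0$, then (iv) and Theorem~\ref{thm:stab}(c) give $\ms(G)\geq ch^de^{1/(C\eta)}$. For small $\eta$ this contradicts $\ms(G)\leq\ms(L_-)\leq Cb^d$. Hence all arrows within the support of $U$ act on $G$ by quasi-isomorphisms. No arrow leaves that support, and it is a product of intervals. It follows that evaluation at $o$ gives $\Hom(U,G)\cong H^0(G_o)$.

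By Step 2, we have $\Hom(L_+/U,G)=0$. Suppose that the second map in \eqref{eq:two} is nonzero. Then it is nonzero on $U$, so $(L_-)_o\to H^0(G_o)$ is injective. By duality, $H^0(F_o)\to(L_+)_o$ is surjective. Since $\theta_o$ is an isomorphism, the composite $F\to L_+\to L_-\to G$ is nonzero. This is impossible, because the phases of $F$ exceed those of $G$. So the second map is zero, and the first one is its dual.

\emph{Step 4: conclusion.} Let $\cH^j$ denote cohomology in the heart of phases $(-\frac12,\frac12]$. On this heart we have $\re Z\geq0$. By Step 3, $\cH^j(\theta)=0$ for $j\neq0$. So $\cH^j(L_+)$ is a quotient of $\cH^{j-1}(\operatorname{cone}\theta)$ for $j\neq0$. We obtain
\[
\re Z(L_+)\,\geq\,-\sum_{j\neq0}\re Z\bigl(\cH^j(L_+)\bigr)\,\geq\,-\ms(\operatorname{cone}\theta).
\]
By \eqref{eq:small}, this gives $\re Z(V)\geq-Cb^de^{-\kappa b^2}$. Put $x^0=(-s,\dots,-s)$ and let $\varepsilon\to0$. We find
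\[
\re\int_{[-b,b]^d}e^{\Phi(x^0+i\xi)}\,d\xi\,\geq\,-Cb^de^{-\kappa b^2}.
\]
Now let $b\to\infty$, and move $x^0$ to $0$ by Cauchy's theorem. This proves \eqref{eq:gauss}.
\end{proof}

The proof of Theorem~\ref{thm:main} is complete. We close with some consequences. For a positive integer $l$, the Riesz kernel $q_l$ is the fundamental solution of $p(\partial)^l$ that is supported in $\cC^*$.

\begin{cor}
If $2l\geq n-2$, then this fundamental solution is a positive measure. In particular, it is positive for every homogeneous hyperbolic operator with constant real coefficients in at most four variables, normalized by $p(e)>0$.
\end{cor}

\begin{exmp}
The specialized V\'amos polynomial
\[
p=x_1^2x_2^2+4(x_1+x_2+x_3+x_4)(x_1x_2x_3+x_1x_2x_4+x_1x_3x_4+x_2x_3x_4)
\]
is discussed in \cite[Section 4]{KMS} because no power of it has a definite determinantal representation. Here $n=4$. So $p^{-\alpha}$ is completely monotone for all $\alpha\geq1$, including the rational function $1/p$. The bound in \cite{Wei} gives $\alpha\geq65536$.
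\end{exmp}

Homogeneous polynomials with the half-plane property are hyperbolic with respect to every positive vector. Hence Theorem~\ref{thm:main} also yields positivity of power series.

\begin{cor}
Let $p$ be a homogeneous polynomial in $n\geq2$ variables with the half-plane property and nonnegative coefficients. For $\alpha\geq(n-2)/2$ and $c\in\R^n_{>0}$, all Taylor coefficients of $p(c-x)^{-\alpha}$ at $x=0$ are nonnegative.
\end{cor}

This applies to the elementary symmetric polynomials $E_{m,n}$. For $2\leq m<n$ and $\alpha>0$, Scott and Sokal \cite[Conjecture 1.11]{SS} predict complete monotonicity of $E_{m,n}^{-\alpha}$ exactly when $\alpha\geq(n-m)/2$. Necessity was proved in \cite[Theorem 6.6]{KMS}. Theorem~\ref{thm:main} confirms their prediction outside the interval $(n-m)/2\leq\alpha<(n-2)/2$, whose length does not depend on $n$. It does not decide the exponents inside that interval.

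\end{document}
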